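# A Siegel–Tatuzawa theorem for all Rankin–Selberg L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An effective zero free region of Siegel type is proved for $L(s,\pi\times\pi')$ with both $\pi$ and $\pi'$ varying. For each $\pi'$ at most one zero is exceptional as $\pi$ runs over the cuspidal spectrum of every $GL(n)$, and the constant is absolute.

## §1 Introduction

Let $F$ be a number field of degree $d$, and let $\mathfrak F_n$ be the set of unitary cuspidal automorphic representations of $GL(n,\mathbb A_F)$. We call $n$ the rank. Write $\pi[t]=\pi\otimes|\det|^{it}$, and let $C(\pi)$ be the analytic conductor. Each element of $\mathfrak F_n$ is uniquely of the form $\pi[t]$, where $\pi$ lies in the set $\mathfrak F_n^*$ of representations whose central character is trivial on the diagonally embedded positive reals.

Let $\pi\in\mathfrak F_n^*$ and $\pi'\in\mathfrak F_{n'}^*$. If one of them is self dual, or if $\pi'=\widetilde\pi$, then $L(s,\pi\times\pi')$ has a zero free region of the classical width, apart from a possible real zero. See [Moreno, 1985], [Humphries, 2019] and [Humphries–Thorner, 2022]. For that real zero, and for general pairs, the known effective region has the shape
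$$\sigma>1-c\,\big(C(\pi)C(\pi')(|t|+2)\big)^{-A},\tag{1.1}$$
where $A$ grows with the ranks [Brumley, 2006].

For real Dirichlet characters, [Siegel, 1935] lowered the exponent to any $\varepsilon>0$ at the cost of an ineffective constant. [Tatuzawa, 1951] made the constant effective by allowing a single exception. Exceptional zeros of Dirichlet L-functions have since been excluded in the preprint [OpenAI, 2026], but no such result is known in general rank.

The theorems of Siegel and Tatuzawa were extended to the $GL(1)$ twists of a given pair in [Harcos–Thorner, 2025a, 2025b]. Recently [Thorner, 2026] obtained
$$\sigma>1-c(n,F,\pi',\varepsilon)\,\big(C(\pi)(|t|+2)\big)^{-\varepsilon}\tag{1.2}$$
for all $\pi\in\mathfrak F_n^*$. The constant in (1.2) is ineffective, and its dependence on $F$ and $\pi'$ is uncontrolled. To our knowledge, Tatuzawa's theorem for the whole family $\mathfrak F_n^*$ has remained open, even for standard L-functions. We prove it in the following form.

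**Theorem 1.3** *There is an absolute, effectively computable constant $c>0$ with the following property. Let $F$ be any number field, let $\pi'\in\mathfrak F_{n'}^*$, and let $0<\varepsilon\le1$. For $\pi\in\mathfrak F_n^*$ and a zero $\beta+i\gamma$ of $L(s,\pi\times\pi')$, put $Q=C(\pi[\gamma])C(\pi')$.*

**(i)** *Let $M\ge n'$. The functions $L(s,\pi\times\pi')$ with $\pi\in\bigcup_{n\le M}\mathfrak F_n^*$ have, taken together, at most one zero, counted with multiplicity, such that*
$$\beta>1-\frac{c\,\varepsilon}{M}\,Q^{-\varepsilon}.$$

**(ii)** *The functions $L(s,\pi\times\pi')$ with $\pi\in\bigcup_{n\ge1}\mathfrak F_n^*$ have, taken together, at most one zero, counted with multiplicity, such that*
$$\beta>1-c\left(\frac{\varepsilon}{m}\right)^2Q^{-\varepsilon m},\qquad m=\max(n,n').$$

If an L-function $L(s)$ has a pole at $s=p$, set $L^*(s)=\frac{s-p}{s-p+1}L(s)$. Otherwise set $L^*=L$. Then $|L^*|\le|L|$ on $\Re(s)=1$, and $L^*(p)$ is the residue.

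**Theorem 1.4** *Let $0<\varepsilon\le1$ and $\pi'\in\mathfrak F_{n'}^*$ with $n'\le M$. For all $\pi\in\bigcup_{n\le M}\mathfrak F_n^*$ with at most one exception, and for all $t\in\mathbb R$,*
$$|L^*(1+it,\pi\times\pi')|\;\gg\;\big(C(\pi)C(\pi')(|t|+2)\big)^{-\varepsilon}.\tag{1.5}$$
*If there is an exceptional $\pi$, its L-function has a zero $\rho_e$ such that (1.5) holds with the extra factor $\min(1,|1+it-\rho_e|)$ on the right. The implied constants are effectively computable and depend only on $M$, $d$ and $\varepsilon$.*

Taking $\pi'$ trivial gives Tatuzawa's theorem for the standard L-functions of $GL(n)$. Letting the constant depend on the one exceptional zero recovers (1.2). Taking $\varepsilon=1/\log Q_0$ in part (i) gives a Landau–Page theorem for $Q\le Q_0$.

A lower bound of the type (1.5), uniform in both representations, is conjectured in [Goldfeld–Stade–Woodbury, 2022]. Theorem 1.4 shows that, among any $R$ representations of rank at most $M$, it fails for at most $R$ of the $R^2$ ordered pairs.

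We do not show that the exception is absent. In particular, the exceptional partner of $\pi'$ might be $\widetilde{\pi}'$ itself. So we obtain no new unconditional lower bound for an individual adjoint L-value.

The proof compares two estimates for a weighted mean square $\mathcal I_k$ of the Hecke eigenvalues of the Eisenstein representation $\widetilde{\pi}'\boxplus\pi$ (definition 5.1). One exceptional zero forces $\mathcal I_k$ to be small (theorem 5.4). A second zero anywhere in the family forces it to be large (theorem 6.1).

The idea of combining two power sum inequalities with Cauchy–Schwarz against a third representation is due to [Thorner, 2026]. Lemma 5.5 adapts the zero repulsion argument of [Lagarias–Montgomery–Odlyzko, 1979] and [Moreno, 1985]. The new step is to apply Cauchy–Schwarz directly to high derivatives at a single real point, so that only zeros near $s=1$ matter. This needs no contour integration, no earlier zero free region, and no progress towards the Ramanujan conjecture. It also loses no logarithms, and the constants do not depend on the field or the ranks.

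## §2 Basic notation

Until §8, all implied constants are absolute and effective. For $\pi\in\mathfrak F_n$ and $\tau\in\mathfrak F_{n'}$, write $L(s;\pi,\tau)$ for the finite part of $L(s,\pi\times\widetilde\tau)$, and put
$$-\frac{L'}{L}(s;\pi,\tau)=\sum_{\mathfrak n}\frac{a(\mathfrak n;\pi,\tau)}{\mathrm N\mathfrak n^{s}}.$$
We use the following four standard facts. For (a) and (b) see [Jacquet–Shalika, 1981], [Shahidi, 1981], [Jacquet–Piatetski-Shapiro–Shalika, 1983], [Mœglin–Waldspurger, 1989] and [Gelbart–Shahidi, 2001].

**(a)** The series is supported on prime powers and converges absolutely for $\Re(s)>1$. We have $|a(\mathfrak n;\pi,\tau)|\le nn'\,\mathrm N\mathfrak n\log\mathrm N\mathfrak n$, and
$$a(\mathfrak n;\tau,\pi)=\overline{a(\mathfrak n;\pi,\tau)},\qquad L(s;\pi[t],\tau[u])=L(s+it-iu;\pi,\tau).$$

**(b)** There are $q\ge1$ and $\mu_j\in\mathbb C$ with $\Re(\mu_j)>-1$ such that
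$$\Lambda(s)=q^{s/2}\prod_{j=1}^{nn'd}\Gamma_{\mathbb R}(s+\mu_j)\cdot L(s;\pi,\tau)$$
is a constant multiple of $\overline{\Lambda(1-\bar s)}$. Both $L$ and $\Lambda$ are entire unless $\pi=\tau[u]$ for some $u\in\mathbb R$. In that case the only pole of $L$ is a simple pole at $p=1-iu$, and $\Lambda$ has simple poles at $p$ and $p-1$. Put $\xi(s)=(s-p)(s-p+1)\Lambda(s)$ in that case, and $\xi=\Lambda$ otherwise. Then $\xi$ is entire of order one. The function $L$ has no zero with $\Re(s)\ge1$.

**(c)** Put $C(\pi,\tau)=q\prod_j(3+|\mu_j|)$. When $\tau$ is the trivial character, this is $C(\pi)$. It includes the discriminant of $F$ and satisfies
$$C(\widetilde\pi)=C(\pi)\ge3^{nd},\qquad C(\pi[t])\le(1+|t|)^{nd}\,C(\pi).$$
In general
$$\log C(\pi,\tau)\ll n'\log C(\pi)+n\log C(\tau).\tag{2.1}$$
At the finite places this is [Bushnell–Henniart, 1997]. At the infinite places it reduces by additivity to parameters of dimension at most two; see Brumley's appendix to [Humphries, 2019].

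An isobaric sum will mean a finite sum of unitary cuspidal representations. For isobaric sums $\Pi_1,\Pi_2$, define $L(s;\Pi_1,\Pi_2)$ as the product of the $L(s;\pi,\tau)$ over all pairs of summands. Define $a(\mathfrak n;\Pi_1,\Pi_2)$ as the corresponding sum.

**(d)** For every isobaric sum $\Pi$ and every $\mathfrak n$, ramified or not, $a(\mathfrak n;\Pi,\Pi)\ge0$ [Hoffstein–Ramakrishnan, 1995, Lemma a].

Finally, let $Z(\Pi_1,\Pi_2)$ and $P(\Pi_1,\Pi_2)$ be the multisets of all zeros, trivial ones included, and all poles of the factors $L(s;\pi,\tau)$. Every point of these multisets has real part at most $1$.

## §3 Coefficients and zeros of Rankin–Selberg L-functions

Both lemmas of this section are close to known results; compare [Soundararajan–Thorner, 2019] and Brumley's appendix to it. We give proofs because we need isobaric sums and absolute constants.

**Lemma 3.1** *For isobaric sums $\Pi_1,\Pi_2$ we have*
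$$|a(\mathfrak n;\Pi_1,\Pi_2)|^2\le a(\mathfrak n;\Pi_1,\Pi_1)\,a(\mathfrak n;\Pi_2,\Pi_2).$$

**Proof:** Apply (d) to the sum of $u$ copies of $\Pi_1[t]$ and $v$ copies of $\Pi_2$. This gives
$$u^2a(\mathfrak n;\Pi_1,\Pi_1)+v^2a(\mathfrak n;\Pi_2,\Pi_2)+2uv\,\Re\big(\mathrm N\mathfrak n^{-it}a(\mathfrak n;\Pi_1,\Pi_2)\big)\ge0.$$
Choose $t$ so that the real part equals $-|a(\mathfrak n;\Pi_1,\Pi_2)|$. By homogeneity and continuity the inequality then holds for all real $u,v>0$, and the lemma follows. ∎

**Lemma 3.2** *Let $\pi,\tau$ be cuspidal of rank at most $m$, and let $\mathcal L\ge m\log\max(C(\pi),C(\tau))$. Let $\Omega$ be the multiset formed by the zeros of $\xi$ and the points $-\mu_j$. Then for $0<r\le1$ and $\sigma=1+r$,*
$$\Re\,\frac{(L^*)'}{L^*}(\sigma;\pi,\tau)=\sum_{\omega\in\Omega}\Re\frac1{\sigma-\omega}+O(\mathcal L),\tag{3.3}$$
$$\sum_{\mathfrak n}\frac{|a(\mathfrak n;\pi,\tau)|}{\mathrm N\mathfrak n^{\sigma}}+\sum_{\omega\in\Omega}\Re\frac1{\sigma-\omega}\ll\frac1r+\mathcal L,\tag{3.4}$$
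$$\sum_{\omega\in Z(\pi,\tau)}\frac{r^2}{|1+r-\omega|^2}\ll1+r\mathcal L.\tag{3.5}$$

**Proof:** The Hadamard product and the functional equation give
$$\Re\frac{\xi'}{\xi}(\sigma)=\sum_{\xi(\rho)=0}\Re\frac1{\sigma-\rho},$$
as in [Iwaniec–Kowalski, 2004, Theorem 5.6]. For $\Re(z)>0$, Stirling's formula gives
$$\frac{\Gamma_{\mathbb R}'}{\Gamma_{\mathbb R}}(z)=-\frac1z+\frac{\Gamma_{\mathbb R}'}{\Gamma_{\mathbb R}}(z+2)=-\frac1z+O\big(\log(3+|z|)\big).$$
Together with (2.1), these two formulas prove (3.3).

Every term of the sum over $\Omega$ is positive. So (3.3) with $\tau=\pi$ shows that $-\frac{L'}{L}(\sigma;\pi,\pi)\le 1/r+O(\mathcal L)$, and the same holds for $\tau$. Lemma 3.1 now bounds the first sum in (3.4). The bound for the second sum then follows from (3.3).

For $\omega\in\Omega$ we have $\Re\frac1{\sigma-\omega}\ge r/|\sigma-\omega|^2$. By (3.4), these points contribute $O(1+r\mathcal L)$ to (3.5). The remaining zeros of $L$ lie among the points $-\mu_j-2l$ with $l\ge1$. They contribute at most $r^2nn'd\sum_{l\ge1}(2l)^{-2}\ll r\mathcal L$. ∎

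In the half plane $\Re(s)>0$, the multisets $\Omega$ and $Z(\pi,\tau)$ coincide.

## §4 Power sums

For $x>0$ and an integer $k\ge2$, define
$$S_k(x;\Pi_1,\Pi_2):=\frac{x^k}{(k-1)!}\sum_{\mathfrak n}\frac{a(\mathfrak n;\Pi_1,\Pi_2)(\log\mathrm N\mathfrak n)^{k-1}}{\mathrm N\mathfrak n^{1+x}},\qquad z_x(\omega):=\frac{x}{1+x-\omega}.$$
Note that $|z_x(\omega)|\le1$ when $\Re(\omega)\le1$.

Each factor $L(s;\pi,\tau)$, with its pole removed, is entire of order at most one. Differentiating the logarithm of its Hadamard product $k$ times gives the exact formula
$$S_k(x;\Pi_1,\Pi_2)=\sum_{p\in P(\Pi_1,\Pi_2)}z_x(p)^k-\sum_{\omega\in Z(\Pi_1,\Pi_2)}z_x(\omega)^k.\tag{4.1}$$
By (d), lemma 3.1 and Cauchy–Schwarz,
$$S_k(x;\Pi_1,\Pi_1)\ge0,\qquad|S_k(x;\Pi_1,\Pi_2)|^2\le S_k(x;\Pi_1,\Pi_1)\,S_k(x;\Pi_2,\Pi_2).\tag{4.2}$$

We need two results from [Montgomery, 1994, pp. 173 and 94]. They also appear as propositions 2.2 and 2.1 of [Thorner, 2026].

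**Lemma 4.3 (Lagarias–Montgomery–Odlyzko)** *Let $w_1,w_2,\ldots\in\mathbb C$ satisfy $|w_i|\le|w_1|\ne0$, and suppose $\lambda:=|w_1|^{-1}\sum_i|w_i|$ is finite. Then there is an integer $1\le j\le24\lambda$ with $\Re\sum_iw_i^j\ge\frac18|w_1|^j$.*

**Lemma 4.4 (Turán)** *Let $w_1,\ldots,w_\nu\in\mathbb C$ and $K\ge\nu$. Then there is an integer $K\le k\le2K$ with $|w_1^k+\cdots+w_\nu^k|\ge(|w_1|/50)^k$.*

## §5 Upper bound for the mean square $\mathcal I_k$

In §§5–6 we fix unitary cuspidal representations $\pi_0,\pi_1,\pi_2$ of rank at most $m$, and we put $\mathcal L=m\max_j\log C(\pi_j)$. We make the following assumption.

**(H)** *There are real numbers $\beta_j=1-\delta_j$ with $L(\beta_j;\pi_j,\pi_0)=0$ for $j=1,2$. If $(\pi_1,\beta_1)=(\pi_2,\beta_2)$, then this zero is multiple.*

**Definition 5.1 (The mean square $\mathcal I_k$)** *Let $0<r\le1$, $h=10^{-6}r$ and $\Pi=\pi_0\boxplus\pi_2$. For $k\ge2$ set*
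$$\mathcal I_k:=S_k(h;\Pi,\Pi).$$

By (3.5) there is an absolute constant $B\ge2$ such that the integer $K:=\lceil B(1+r\mathcal L)\rceil$ satisfies
$$\sum_{\omega\in Z\cup P}|z_x(\omega)|^2\le\frac K4\qquad(x=h\text{ or }x=r).\tag{5.2}$$
Here $Z$ and $P$ belong to any one of the pairs $(\Pi,\Pi)$, $(\Pi,\pi_1)$, $(\pi_1,\pi_1)$. Throughout §§5–6 we also assume that
$$\delta_1\le h,\qquad\delta_2\le10^{-18K}\,r.\tag{5.3}$$

**Theorem 5.4 (Upper bound for $\mathcal I_k$)** *For every integer $K\le k\le2K$,*
$$\boxed{\mathcal I_k\le5k\cdot10^{-6k}.}$$

We first pair each pole of $L(s;\Pi,\Pi)$ with a zero. Mark one copy of $\beta_2$ among the zeros of $L(s;\pi_2,\pi_0)$, and one copy among the zeros of $L(s;\pi_0,\pi_2)$. If $\pi_2$ is not of the form $\pi_0[u]$, then $P(\Pi,\Pi)=\{1,1\}$ and we mark nothing else.

If $\pi_2=\pi_0[u]$, then $P(\Pi,\Pi)=\{1,1,1+iu,1-iu\}$. In this case $L(s;\pi_0,\pi_0)=L(s;\pi_2,\pi_2)$ vanishes at $\beta_2\pm iu$. We then also mark one copy of $\beta_2+iu$ in $L(s;\pi_0,\pi_0)$ and one copy of $\beta_2-iu$ in $L(s;\pi_2,\pi_2)$.

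In both cases the marked zeros form the multiset $P(\Pi,\Pi)-\delta_2$. Let $Z'\subset Z(\Pi,\Pi)$ be the multiset of unmarked zeros.

**Lemma 5.5** *Every $\omega\in Z'$ satisfies $|\omega-1|>r$.*

**Proof of lemma 5.5:** The derivative of $z_x(w)^k$ has modulus at most $k/x$ in $\Re(w)\le1$. There are at most four poles, so (4.1) gives
$$\Big|S_k(x;\Pi,\Pi)+\sum_{\omega\in Z'}z_x(\omega)^k\Big|\le\frac{4k\delta_2}{x}.\tag{5.6}$$
Since $S_{2j}(r;\Pi,\Pi)\ge0$, it follows that
$$\Re\sum_{\omega\in Z'}z_r(\omega)^{2j}\le\frac{8j\delta_2}{r}\qquad(j\ge1).$$

Suppose some $\omega\in Z'$ has $|\omega-1|\le r$. Then the largest of the numbers $|z_r(\omega)|^2$ is at least $1/4$. By (5.2), lemma 4.3 applies to the numbers $z_r(\omega)^2$ with $\lambda\le K$. Hence $\frac18\,4^{-j}\le8j\delta_2/r$ for some $j\le24K$. This gives
$$\frac{\delta_2}{r}\ge\frac{4^{-24K}}{1536K}\ge\big(1536\cdot4^{24}\big)^{-K}>10^{-18K},$$
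contrary to (5.3). ∎

**Proof of theorem 5.4:** Let $\omega\in Z'$. By lemma 5.5 we have $|1+h-\omega|\ge|1-\omega|>r$, and therefore $|1+r-\omega|\le2|1+h-\omega|$. So
$$|z_h(\omega)|^k=10^{-6k}\left(\frac r{|1+h-\omega|}\right)^k\le4\cdot10^{-6k}\,|z_r(\omega)|^2.$$
By (5.2), these terms sum to at most $K\cdot10^{-6k}$. Since $2\le K\le k\le2K$, assumption (5.3) gives
$$\frac{4k\delta_2}{h}\le4k\cdot10^{6-9k}\le4k\cdot10^{-6k}.$$
The theorem now follows from (5.6) with $x=h$. ∎

## §6 Lower bound for the mean square $\mathcal I_k$

**Theorem 6.1 (Lower bound for $\mathcal I_k$)** *There is an integer $K\le k\le2K$ such that*
$$\boxed{\mathcal I_k\ge k^{-1}\cdot10^{-4k}.}$$

We will detect the zero $\beta_1$ of $L(s;\Pi,\pi_1)$. The next lemma shows that no pole is close enough to hide it.

**Lemma 6.2** *Every $p\in P(\Pi,\pi_1)$ satisfies $|p-1|>r/2$.*

**Proof of lemma 6.2:** Otherwise $\pi_j=\pi_1[v]$ for some $j\in\{0,2\}$ and some $|v|\le r/2$. Then the factor
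$$L(s;\pi_j,\pi_0)=L(s+iv;\pi_1,\pi_0)$$
of $L(s;\Pi,\Pi)$ vanishes at $\omega=\beta_1-iv$, and $|\omega-1|\le h+r/2\le r$. At most one zero of this factor is marked. By lemma 5.5, $\omega$ must be a simple zero of the factor, and it must be the marked one.

If $j=2$, the marked zero is $\beta_2$, so $v=0$ and $\beta_1=\beta_2$. If $j=0$, then $\pi_2=\pi_0[u]$ for some $u$, and the marked zero is $\beta_2+iu$. So $u=-v$ and $\beta_1=\beta_2$.

In either case $(\pi_1,\beta_1)=(\pi_2,\beta_2)$. By (H) the zero is then multiple, which is a contradiction. ∎

**Proof of theorem 6.1:** Split formula (4.1) for $S_k(h;\Pi,\pi_1)$ according to whether $|\omega-1|\le r/2$ or not.

For a zero or pole with $|\omega-1|>r/2$, we have $|1+h-\omega|>r/2$ and $|1+r-\omega|\le3|1+h-\omega|$. Hence
$$|z_h(\omega)|^k\le\tfrac94\,(2\cdot10^{-6})^k\,|z_r(\omega)|^2.$$
By (5.2), for $k\ge K$ these points contribute at most
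$$K(2\cdot10^{-6})^k\le\tfrac12\,100^{-k}.$$

By lemma 6.2, all points with $|\omega-1|\le r/2$ are zeros. Each has $|z_r(\omega)|\ge2/3$, so by (5.2) there are at most $K$ of them. One of them is $\beta_1$, which is a zero of $L(s;\pi_0,\pi_1)$, and $z_h(\beta_1)\ge1/2$ by (5.3). Lemma 4.4 gives an integer $K\le k\le2K$ for which their power sum has modulus at least $100^{-k}$. For this $k$,
$$|S_k(h;\Pi,\pi_1)|\ge\tfrac12\,100^{-k}.$$

On the other hand, (4.1) and (5.2) give $S_k(h;\pi_1,\pi_1)\le K/4\le k/4$. The theorem follows from (4.2). ∎

## §7 The zero free region

**Proposition 7.1** *There is an absolute, effective constant $A\ge1$ with the following property. If $\pi_0,\pi_1,\pi_2$ satisfy* (H), *and $10^6\delta_1\le r\le1$, then*
$$\delta_2>r\exp\big(-A(1+r\mathcal L)\big).$$

**Proof:** If (5.3) held, theorems 5.4 and 6.1 would give $100^k\le5k^2$ for some $k\ge2$, which is false. The first inequality in (5.3) holds by hypothesis, so the second one fails. Since $K\le(B+1)(1+r\mathcal L)$, we may take $A=18(B+1)\log10$. ∎

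**Proof of theorem 1.3:** Put $c=10^{-6}e^{-A}/(2A)$. Suppose the family has two zeros in the stated region. Say they are $\beta_j+i\gamma_j$, belonging to $L(s,\pi_j^*\times\pi')$, for $j=1,2$. Set
$$\pi_0=\widetilde{\pi}',\qquad\pi_j=\pi_j^*[\gamma_j],\qquad\ell_j=\log\big(C(\pi_j)C(\pi')\big),\qquad\ell=\max(\ell_1,\ell_2).$$
The representation $\pi_j$ determines both $\pi_j^*$ and $\gamma_j$, so (H) holds. Number the zeros so that $\delta_2\le\delta_1$. Then $\delta_2$ is smaller than each of the two assumed upper bounds.

**Part (i).** We have $\delta_1<c\varepsilon/M$ and $\delta_2<(c\varepsilon/M)e^{-\varepsilon\ell}$. Apply proposition 7.1 with $m=M$ and $r=\varepsilon/(2AM)$. Then $10^6\delta_1\le r\le1$ and $\mathcal L\le M\ell$, so
$$\delta_2>\frac{e^{-A}\varepsilon}{2AM}\,e^{-\varepsilon\ell/2}.$$
This is a contradiction.

**Part (ii).** Let $m_j$ be the larger of the ranks of $\pi_j$ and $\pi'$. Put
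$$m=\max(m_1,m_2),\qquad T=\max(m_1\ell_1,m_2\ell_2),\qquad r=\frac{\varepsilon T}{2Am\ell}\le1.$$
Since $m_j,\ell_j\ge1$, we have $m\ell\le(m_1\ell_1)(m_2\ell_2)\le m_1\ell_1T$. Using $e^{-x}\le1/x$, we get
$$10^6\delta_1<10^6c\,\varepsilon^2e^{-\varepsilon m_1\ell_1}\le\frac{\varepsilon}{2Am_1\ell_1}\le r.$$
Also $\mathcal L\le m\ell$ and $T\ge\ell$. Proposition 7.1 therefore gives
$$\delta_2>\frac{e^{-A}\varepsilon}{2Am}\,e^{-\varepsilon T/2}.$$
By assumption, $\delta_2<c\varepsilon^2/m^2$ and $\delta_2<c\varepsilon^2e^{-\varepsilon T}$. The geometric mean of these two bounds gives $\delta_2<c\varepsilon^2m^{-1}e^{-\varepsilon T/2}$, which is again a contradiction. ∎

## §8 Lower bounds on the line $\Re(s)=1$

The following lemma is a weak form of a theorem of [Li, 2010].

**Lemma 8.1** *Let $\pi,\tau$ be unitary cuspidal of rank at most $M$, and let $0<\eta\le1$. Then*
$$|L(1+\eta;\pi,\tau)|\gg_{M,d,\eta}\big(C(\pi)C(\tau)\big)^{-\eta},$$
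*with an effective constant.*

**Proof:** Let $y\ge2$. There are at most $dy$ prime power ideals of norm at most $y$. We use (a) for these and (3.4) for the others. This gives
$$\big|\log L(1+\eta;\pi,\tau)\big|\le\sum_{\mathfrak n}\frac{|a(\mathfrak n;\pi,\tau)|}{\mathrm N\mathfrak n^{1+\eta}\log\mathrm N\mathfrak n}\le M^2dy+O\left(\frac{\eta^{-1}+M\log(C(\pi)C(\tau))}{\log y}\right).$$
Take $\log y$ to be a large absolute multiple of $M/\eta$. ∎

**Proof of theorem 1.4:** Let $0<\eta\le1/2$ be chosen below in terms of $M,d,\varepsilon$. Apply theorem 1.3(i) with $\eta$ in place of $\varepsilon$. If there is an exceptional zero, call it $\rho_e$, and let $\pi_e$ be the corresponding representation.

Fix $\pi$ and $t$, and put
$$L(s)=L(s,\pi[t]\times\pi'),\qquad Q=C(\pi[t])C(\pi'),\qquad\mathcal L=M\log Q,\qquad\kappa=\frac{c\eta}{M}\,Q^{-2\eta}.$$
If $|\gamma-t|\le1$, then $C(\pi[\gamma])C(\pi')\le Q^2$ by (c). Hence $L(s)$ has at most one zero $\omega_e$ in the disc $|s-1|<\kappa$. If it has one, then $\pi=\pi_e$ and $\omega_e=\rho_e-it$. In what follows, terms involving $\omega_e$ are omitted when there is no such zero.

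Let $1<\sigma\le1+\eta$. Every other point $\omega\in\Omega$ satisfies $|\sigma-\omega|\ge\kappa$, and so
$$\Re\frac1{\sigma-\omega}\le4\,\Re\frac1{\sigma+\kappa-\omega}.$$
Now apply (3.3) at $\sigma$ and (3.4) at $\sigma+\kappa$. We obtain
$$\Re\frac{(L^*)'}{L^*}(\sigma)\le\Re\frac1{\sigma-\omega_e}+O\left(\frac1{\sigma-1+\kappa}+\mathcal L\right).$$
Integrating from $1$ to $1+\eta$ gives
$$\log\left|\frac{L^*(1+\eta)}{L^*(1)}\right|\le\log\left|\frac{1+\eta-\omega_e}{1-\omega_e}\right|+O\big(\log(2M)+M\eta\log Q\big).$$

Here $|1+\eta-\omega_e|\le1$ and $|1-\omega_e|=|1+it-\rho_e|$. Also $|L^*(1+\eta)|\ge\frac\eta2|L(1+\eta)|$. By lemma 8.1,
$$|L^*(1+it,\pi\times\pi')|\gg_{M,d,\eta}Q^{-O(M\eta)}\cdot\begin{cases}\min(1,|1+it-\rho_e|),&\text{if }\pi=\pi_e,\\1,&\text{otherwise.}\end{cases}$$
Finally, $Q\le\big(C(\pi)C(\pi')(|t|+2)\big)^{Md}$. The theorem follows on taking $\eta$ to be a small absolute multiple of $\varepsilon/(M^2d)$. ∎
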